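\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pv}{\mathrm{p.v.}\!}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Generic smoothness of nonlocal minimal surfaces\\ in the critical dimension}
\author{Claude}
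\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $s\in(0,1)$. We prove that, for a generic metric on a closed manifold of dimension at least three, a nonlocal $s$-minimal hypersurface of finite Morse index whose singularities are all isolated and conical has no singularities at all. No minimizing property is required, the tangent cones need not be strictly stable, and their uniqueness is not used.

It follows that the min-max hypersurfaces of Caselli, Florit-Simon and Serra are generically smooth in the first dimension where singular stable cones exist. In particular, for every $s\in(0,1)$ a generic closed four-manifold contains infinitely many smooth $s$-minimal hypersurfaces. For $s$ close to $1$, so does a generic closed eight-manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

Nonlocal minimal surfaces, introduced in \cite{CRS}, are the critical points of the fractional perimeter. They can be defined on any closed connected Riemannian manifold $(M^n,g)$. Following \cite{CFS1}, let $H_g$ be the heat kernel and, for $s\in(0,1)$, put
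\begin{equation}\label{kernel}
K_g(x,y)=c_{n,s}\int_0^\infty H_g(x,y,t)\,\frac{dt}{t^{1+s/2}},\qquad
\Per_s(E)=2\int_E\int_{E^c}K_g(x,y)\,dV_x\,dV_y .
\end{equation}
We choose $c_{n,s}$ so that the kernel of $\R^n$ is $|x-y|^{-n-s}$. The boundary $\partial E$ is an \emph{$s$-minimal surface} if $\Per_s(E)$ is finite and stationary along the flow of every smooth vector field. It has \emph{Morse index at most $m$} if the second variation is not negative definite on any $(m+1)$-dimensional space of vector fields. Sets are identified with their measure-theoretic interiors, and $n\ge3$ throughout.

The nonlocal version of Yau's conjecture was proved in \cite{CFS2}. For every $\mathfrak p\ge1$ there is an $s$-minimal surface of index at most $\mathfrak p$ and perimeter comparable to $\mathfrak p^{s/n}$. It belongs to $\mathcal A_{\mathfrak p}(M,g)$, where $\mathcal A_m(M,g)$ is the class of sharp-interface limits of fractional Allen--Cahn solutions of index at most $m$. These surfaces may be singular. Let $n_s^*$ be the least dimension $n\ge3$ in which there is a non-flat $s$-minimal cone that is smooth and stable in $\R^n\setminus\{0\}$. The surfaces are smooth if $n<n_s^*$, and they have a discrete singular set if $n=n_s^*$. It is known that
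\begin{itemize}
\item $n_s^*\ge4$ for every $s\in(0,1)$, by \cite{Tho} (see also \cite{Tsi});
\item $n_s^*=8$ for $s$ close to $1$, by \cite{DSTV}, which builds on \cite{CDSV};
\item $n_s^*\le7$ for $s$ close to $0$, by \cite{DPW}.
\end{itemize}
So these results give smoothness for all $s$ only when $n=3$, and no classification of cones can give it when $n=n_s^*$. We prove smoothness in that dimension for generic metrics. Here $\G$ is the space of smooth metrics on $M$ with the $C^\infty$ topology, and a residual set is one that contains a countable intersection of open dense sets.

\begin{theorem}[\textbf{Smooth Yau-type theorem in the critical dimension}]\label{yau}
Let $s\in(0,1)$ and let $M$ be a closed connected manifold of dimension $3\le n\le n_s^*$. For $g$ in a residual subset of $\G$, every element of $\bigcup_m\mathcal A_m(M,g)$ is a smooth embedded hypersurface. Hence, for such $g$ and every $\mathfrak p\ge1$, there is a smooth $s$-minimal surface $\partial E^{\mathfrak p}$ of index at most $\mathfrak p$ with
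\[
C^{-1}\mathfrak p^{s/n}\le\Per_s(E^{\mathfrak p})\le C\,\mathfrak p^{s/n},\qquad C=C(M,g,s).
\]
This applies to $n=4$ for every $s\in(0,1)$, and to $n=8$ for $s$ close to $1$.
\end{theorem}

Theorem \ref{yau} follows from a result that holds in all dimensions. For $p\in M$ let $E_{p,r}=r^{-1}\exp_p^{-1}(E)$, viewed near the origin of $\R^n$ through an orthonormal frame.

\begin{definition}
A singular point $p\in\partial E$ is \emph{conical} if every sequence $r_j\to0$ has a subsequence along which $E_{p,r_j}$ converges, smoothly on compact subsets of $\R^n\setminus\{0\}$, to a cone with smooth link that is not a half-space, $\varnothing$ or $\R^n$. The cone may depend on the subsequence.
\end{definition}

\begin{theorem}[\textbf{Conical singularities are not generic}]\label{main}
Let $s\in(0,1)$ and let $M$ be a closed connected manifold of dimension $n\ge3$. For $g$ in a residual subset of $\G$, every $s$-minimal surface in $(M,g)$ of finite Morse index whose singular points are all conical is smooth.
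\end{theorem}

For minimizers in $\R^n$, smoothness in one extra dimension for generic exterior data was proved in \cite{DFV}. That result is in the line of Hardt--Simon \cite{HS} and Smale \cite{Sma}, where one compares ordered minimizers. This comparison is not available for min-max surfaces, whose tangent cones are only known to be stable.

For the area functional in dimension eight, the non-minimizing case was studied in \cite{CLS,Wan} and settled by Li and Wang \cite{LW}; see also \cite{CLW}. Theorem \ref{main} is the nonlocal counterpart of their regularity theorem, and we take the general scheme from these works and from \cite{Whi}. One splits the singular solutions into countably many families, shows that the linearized problem in each family has negative index, and concludes by a Sard-type argument. The proof in \cite{LW} relies on uniqueness of tangent cones \cite{Sim} and on Edelen's cone decomposition \cite{Ede}. We use neither. Three ingredients take their place.
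\begin{itemize}
\item[(i)] A \emph{weight that follows the surface}. At each scale, its exponent is determined by the decay rate of the positive Jacobi field on a cone that approximates the surface at that scale. A spectral gap, uniform over compact families of stable cones, allows this cone to drift.
\item[(ii)] An \emph{$L^1$ estimate for the symmetric difference of two solutions}. It is valid down to the singular points and does not require these points to coincide.
\item[(iii)] \emph{Perturbations of the metric away from the surface}. A classical minimal surface does not feel such a perturbation. A nonlocal one feels it through the heat kernel in \eqref{kernel}, as a bounded forcing term. We show that these forcing terms are weak-$*$ dense.
\end{itemize}

\begin{remark}
We do not determine $n_s^*$. In particular, we do not prove that stable cones in $\R^4$ are flat for every $s$, which would make genericity unnecessary when $n=4$. Non-isolated singularities are not treated.
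\end{remark}

\subsection{Overview of the estimates}

The table shows where each step is carried out, first on cones and then on $M$.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & Stable cones & Surfaces in $M$\\ \hline
Decay rate and weight & Lemma \ref{ground} & Lemma \ref{blowup}\\ \hline
Differences of solutions stay below the weight & Proposition \ref{liouville} & Proposition \ref{weighted}\\ \hline
Positive supersolutions exceed the weight & Lemma \ref{nosuper} & Proposition \ref{positive}\\ \hline
Negative index and transversality & --- & Proposition \ref{index}, Lemma \ref{transv}\\ \hline
\end{tabular}
\end{center}

\section{The Jacobi operator on a closed manifold \texorpdfstring{$(M,g)$}{(M,g)}}

Geodesic balls are denoted by $B_r$, Euclidean balls by $\B_r$, and surface measure by $\sigma$. We write $u_E=\chi_E-\chi_{E^c}$, and $\nu$ is the outer unit normal. We set
\[
\beta=\frac{n-2-s}{2}>0 .
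\]

\subsection{Properties of the kernel}

Fix a reference metric $g_*$. For $\Lambda\ge1$, let $\G_\Lambda$ be the closed set of $g\in\G$ with $\Lambda^{-1}g_*\le g\le\Lambda g_*$ and $\|g\|_{C^{10}(g_*)}\le\Lambda$. Unless we say otherwise, constants depend only on $M$, $s$ and $\Lambda$.

Let $g\in\G_\Lambda$. By \cite[Theorem 2.13]{CFS1}, in charts of uniform size the function $k(x,z)=K_g(x,x+z)$ satisfies
\begin{equation}\label{kbounds}
\big|k(x,z)-g_x(z,z)^{-\frac{n+s}{2}}\big|\le \frac{C}{|z|^{n+s-1}},\qquad
|\partial_x^a\partial_z^bk(x,z)|\le\frac{C}{|z|^{n+s+|b|}}\quad(|a|+|b|\le4).
\end{equation}
Away from the diagonal, $K_g$ is positive and smooth with uniform bounds, and it depends continuously on $g$. Symmetry gives $k(x,-z)=k(x-z,z)$. Therefore $k$ and $\partial_xk$ are even in $z$ up to errors $O(|z|^{1-n-s})$.

For $t\le1$ the rescaled metric $t^{-2}g$ has kernel $t^{n+s}K_g$. This kernel obeys the same bounds and converges in normal coordinates to $|x-y|^{-n-s}$ as $t\to0$. We also use the standard estimates
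\begin{equation}\label{heat}
|\nabla H_g(x,y,t)|\le Ct^{-\frac{n+1}2}e^{-\frac{d(x,y)^2}{Ct}}\quad(t\le1),\qquad
|\nabla H_g(x,y,t)|\le Ce^{-t/C}\quad(t\ge1).
\end{equation}

At a point where $\partial E$ is $C^2$, define the nonlocal mean curvature by
\[
\Hs_g[E](x)=\frac12\,\pv\int_Mu_E(y)K_g(x,y)\,dV_y .
\]
It vanishes on the smooth part of an $s$-minimal surface.

\begin{definition}[\textbf{Bounded geometry}]
Let $S\subset\partial E$ be finite, $\Sigma=\partial E\setminus S$ and $\rho=\min\{1,\dist(\cdot,S)\}$. The pair $(E,S)$ is \emph{$\Lambda$-regular} if:
\begin{itemize}
\item $\Sigma$ is a $C^{3,1}$ hypersurface whose second fundamental form satisfies $|\nabla^jA|\le\Lambda\rho^{-1-j}$ for $j=0,1,2$;
\item at each $x\in\Sigma$, both $E$ and $E^c$ contain a tangent ball of radius $\rho(x)/\Lambda$.
\end{itemize}
For cones in $\R^n$ we take $S=\{0\}$ and $\rho=|x|$.
\end{definition}

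A $\Lambda$-regular pair satisfies $\sigma(\Sigma\cap B_r(x))\le Cr^{n-1}$ for all $x$ and $r$. We say that such pairs \emph{converge} if the sets converge in $L^1_{\rm loc}$, the singular sets converge, and the boundaries converge as $C^3$ graphs away from the limit singular set. We use this notion on $M$ and also for rescalings that converge to $\R^n$.

\subsection{Linearization of the equation}

Let $(E,S)$ be $\Lambda$-regular, with $\Hs_g[E]=0$ on $\Sigma$. Fix a point of $\Sigma$ and rescale so that its distance to $S$ is a large constant. Choose coordinates in which $dV=dx$, and a cylinder $Z=B'\times(-1,1)$ in which $E$ is the subgraph of a function $f$.

Let $E'$ be another set, which in $Z$ is the subgraph of a function $f'$ that is $C^3$-close to $f$. Suppose that $\Hs_g[E']=\ep F$ for some $\ep>0$, and put
\[
v=\frac{f'-f}{\ep},\qquad \mu=\frac{\chi_{E'}-\chi_E}{\ep}\,dV,\qquad X_t(x')=\big(x',(1-t)f(x')+tf'(x')\big).
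\]
Let $u_t$ be equal to $1$ below the graph $X_t$ and to $-1$ above it inside $Z$, and to $(1-t)u_E+tu_{E'}$ outside $Z$. Differentiate $\frac12\pv\int u_t\,K_g(X_t(x'),\cdot)$ in $t$ and integrate over $[0,1]$. For $x'\in\frac12B'$ this gives
\begin{equation}\label{lin}
\pv\int_{B'}\big(v(y')-v(x')\big)\kappa(x',y')\,dy'+q(x')v(x')
=F-\int_{M\setminus Z}\int_0^1K_g(X_t(x'),y)\,dt\,d\mu(y),
\end{equation}
where $\kappa(x',y')=\int_0^1K_g(X_t(x'),X_t(y'))\,dt$ is symmetric and comparable to $|x'-y'|^{-n-s}$.

The coefficient $q$ is the average in $t$ of the derivative obtained by raising the point and the graph together. That derivative equals
\[
\frac12\,\pv\int_Zu_t(y)\,(\partial_{x_n}+\partial_{y_n})K_g(X_t(x'),y)\,dy
\]
plus terms in which $y$ stays away from $X_t(x')$. By \eqref{kbounds}, the kernel in this integral is $O(|z|^{-n-s})$ and is even up to $O(|z|^{1-n-s})$. The region between the graph and its tangent plane has thickness $O(|z|^2)$, and $s<1$. So $q$ is bounded, and it is continuous under convergence of the metrics and of the sets.

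Take $E'=E$ in $\kappa$ and $q$, and write $v\,dx'=\psi\,d\sigma$. We find that if $\Sigma$ moves with normal speed $\psi$, then $\Hs_g$ changes at the rate
\begin{equation}\label{jacobi}
J\psi(x)=\pv\int_\Sigma\big(\psi(y)-\psi(x)\big)K_g(x,y)\,d\sigma_y+\mathcal V(x)\psi(x),\qquad|\mathcal V|\le C\rho^{-1-s}.
\end{equation}
This is the \emph{Jacobi operator}. In $\R^n$ one has $\mathcal V(x)=\int(1-\nu(x)\cdot\nu(y))|x-y|^{-n-s}d\sigma_y$; see \cite{DPW,FFMMM}. The first variation of $\Per_s$ along $X$ is a negative multiple of $\int\Hs_g\,X\cdot\nu$. Hence the second variation along a field supported away from $S$ is a positive multiple of $Q(X\cdot\nu)$, where
\[
Q(\varphi)=-\int_\Sigma\varphi J\varphi=\frac12\iint_{\Sigma\times\Sigma}(\varphi(x)-\varphi(y))^2K_g(x,y)-\int_\Sigma\mathcal V\varphi^2 .
\]
A \emph{solution} of $J\psi=F$ is a function $\psi\in H^{(1+s)/2}_{\rm loc}(\Sigma)$ such that $Q(\psi,\zeta)=-\int F\zeta$ for all $\zeta\in C^2_c(\Sigma)$. We require $\psi\in L^1(\Sigma)$ on $M$, and $(1+|x|)^{-n-s}\psi\in L^1$ on a cone.

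It is convenient to treat the nonlinear and the linear problems together.

\begin{definition}
A \emph{variation of $E$ with datum $F\in L^\infty$} is a signed measure of one of two types:
\begin{itemize}
\item[(a)] $\mu=\ep^{-1}(\chi_{E'}-\chi_E)\,dV$, where $\ep>0$, $\partial E'$ is $C^3$ outside a finite set, and $\Hs_g[E']=\ep F$ outside that set;
\item[(b)] $\mu=\psi\,d\sigma$, where $J\psi=F$.
\end{itemize}
\end{definition}

Both types satisfy an equation of the form \eqref{lin}; for type (a) this holds wherever $E'$ is $C^3$-close to $E$. It is an equation of order $1+s$ with a symmetric elliptic kernel and a bounded zero-order coefficient. The Caccioppoli inequality and the local boundedness and H\"older estimates of \cite{DKP,Coz} apply to it. After the usual interpolation from $L^2$ to $L^1$, they give $\vartheta>0$ such that
\begin{equation}\label{local}
\|v\|_{C^\vartheta(\frac14B')}+\|v\|_{H^{(1+s)/2}(\frac14B')}\le C\Big(\int\frac{d|\mu|(y)}{(1+\dist(y,Z))^{n+s}}+\|F\|_{L^\infty}\Big).
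\end{equation}

\begin{lemma}[\textbf{Compactness of variations}]\label{compact}
Let $(E_j,S_j)$ be $\Lambda$-regular solutions converging to $(E,S)$, either on $M$ for metrics $g_j\to g$ in $\G_\Lambda$, or after rescaling to $\R^n$. Let $\mu_j$ be variations of $E_j$ with uniformly bounded data $F_j$. For type (a), assume that $E_j'$ converges to $E$ too. Assume that, for a base point $o$, the measures $(1+d(o,\cdot))^{-n-s}|\mu_j|$ are uniformly bounded and have uniformly small mass near $S$ and near infinity.

Then, along a subsequence, $\mu_j\rightharpoonup\psi\,d\sigma$ and $|\mu_j|\rightharpoonup|\psi|\,d\sigma$, where $J\psi=F$ and $F$ is a weak-$*$ limit of the $F_j$.
\end{lemma}

\begin{proof}
By \eqref{local}, in each cylinder the functions $v_j$ subconverge uniformly and weakly in $H^{(1+s)/2}$. Together with the small mass near $S$, this gives the convergence of $\mu_j$ and of $|\mu_j|$. In \eqref{lin}, the coefficients $\kappa$ and $q$ converge to those of $E$. The integral over $M\setminus Z$ converges because the mass near $S$ and near infinity is small. So we may pass to the limit in the weak form of \eqref{lin}.
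\end{proof}

\section{Jacobi fields on stable cones}

Call a subset of $\R^n$ \emph{flat} if it is $\varnothing$, $\R^n$, or a half-space with the origin on its boundary. Let $\mathcal C_\Lambda$ be the family of $\Lambda$-regular cones $\C\subset\R^n$ with zero nonlocal mean curvature such that
\[
Q\ge0\ \text{ on }C^2_c(\partial\C\setminus\{0\}),\qquad|(\C\triangle P)\cap\B_1|\ge\Lambda^{-1}\ \text{ for every flat }P .
\]
This family is compact and invariant under $O(n)$. Its elements are smooth away from the origin by \cite{BFV}. In this section we assume that it is not empty.

\subsection{The positive Jacobi field}

We separate variables, as is done for classical cones in \cite{CHS}. Let $\Gamma=\partial\C\cap\mathbb S^{n-1}$ and
\[
\mathsf k(t,\theta,\theta')=(2\cosh t-2\,\theta\cdot\theta')^{-\frac{n+s}2},\qquad t\in\R,\quad\theta,\theta'\in\Gamma .
\]
Substitute $y=re^t\theta'$ in \eqref{jacobi} and use that $\mathsf k$ is even in $t$. For complex $b$ with $|\operatorname{Re}b|<\frac{n+s}2$ we get
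\begin{equation}\label{sep}
J\big(r^{b-\beta}\varphi(\theta)\big)=r^{b-\beta-1-s}\,T_b\varphi(\theta),
\end{equation}
where
\[
T_b\varphi(\theta)=\pv\int_\Gamma\int_\R\big[\cosh(bt)\varphi(\theta')-\cosh(\beta t)\,\nu(\theta)\cdot\nu(\theta')\,\varphi(\theta)\big]\mathsf k\,dt\,d\theta' .
\]
Note that $T_{-b}=T_b$. The operator $T_0$ is self-adjoint on $L^2(\Gamma)$, with form domain $H^{(1+s)/2}(\Gamma)$ and compact resolvent. The difference $T_b-T_0$ has an integrable kernel, so it is bounded and analytic in $b$. Thus $T_b$ is invertible whenever it is injective.

For real $b$ and $\xi$, symmetrization gives
\begin{align}
-\operatorname{Re}\langle T_{b+i\xi}\varphi,\varphi\rangle&=\frac12\iiint|\varphi(\theta)-e^{i\xi t}\varphi(\theta')|^2\cosh(bt)\,\mathsf k-\int_\Gamma\mathcal V_b|\varphi|^2,\label{re}\\
\operatorname{Im}\langle T_{b+i\xi}\varphi,\varphi\rangle&=\iiint\sinh(bt)\sin(\xi t)\operatorname{Re}\big(\varphi(\theta')\overline{\varphi(\theta)}\big)\,\mathsf k .\label{im}
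\end{align}
The triple integrals are over $\R\times\Gamma\times\Gamma$, and $\mathcal V_b=T_b1$ is bounded.

\begin{lemma}\label{ground}
Let $\C\in\mathcal C_\Lambda$. For $b\in[0,\beta]$, the largest eigenvalue $\lambda(b)$ of $T_b$ is simple and has a smooth positive eigenfunction $\varphi_b$ of unit norm. It is strictly increasing in $b$, and it vanishes at exactly one point $b_*\in[0,\beta)$. The \emph{decay rate}
\[
\gamma(\C):=\beta-b_*
\]
is continuous on $\mathcal C_\Lambda$. In particular $\gamma_0\le\gamma\le\beta$ on $\mathcal C_\Lambda$ for some $\gamma_0>0$.
\end{lemma}

\begin{proof}
Take $\xi=0$ in \eqref{re}. Replacing a sign-changing $\varphi$ by $|\varphi|$ strictly increases $\langle T_b\varphi,\varphi\rangle$. Simplicity follows, and elliptic regularity and the strong maximum principle give that $\varphi_b$ is smooth and positive. Since $\cosh(bt)$ is strictly increasing in $b\ge0$ for $t\neq0$, so is $\lambda$.

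Apply $Q\ge0$ to $r^{-\beta}\varphi(\theta)\eta(L^{-1}\log r)$, where $\eta\in C_c^\infty(\R)$, divide by $L$, and let $L\to\infty$. This gives $\lambda(0)\le0$, which is the angular stability inequality of \cite[Proposition 2.10]{Tsi}; see also \cite[Theorem 2.1]{Tho}. On the other hand,
\[
\langle T_\beta1,1\rangle=\iiint\cosh(\beta t)\big(1-\nu(\theta)\cdot\nu(\theta')\big)\mathsf k>0,
\]
because $\nu$ is not constant on a non-flat cone. So $\lambda(\beta)>0$.

Finally, the quadratic forms depend continuously on $b$ and on $\Gamma$ in $C^3$. Hence so do $\lambda(b)$ and $\varphi_b$, and the unique zero $b_*$ is continuous in $\C$.
\end{proof}

\subsection{A uniform gap and a Liouville theorem}

The next lemma does not need strict stability: the case $b_*=0$ is allowed.

\begin{lemma}\label{gap}
There is $\alpha\in(0,\gamma_0/2]$ such that $T_{b_*+\alpha+i\xi}$ is invertible for all $\C\in\mathcal C_\Lambda$ and all $\xi\in\R$.
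\end{lemma}

\begin{proof}
Suppose not. Then there are cones $\C_j\to\C$, numbers $\alpha_j\downarrow0$ and $\xi_j\in\R$, and functions $\varphi_j$ of unit norm such that $T_{b_j+i\xi_j}\varphi_j=0$ on $\Gamma_j$. Here $b_j=b_*(\C_j)+\alpha_j>0$, and $b_j\to b_*=b_*(\C)$.

\medskip\noindent\textbf{Step 1.} We identify the limit. By \eqref{re}, the triple integrals
\[
\iiint|\varphi_j(\theta)-e^{i\xi_jt}\varphi_j(\theta')|^2\cosh(b_jt)\,\mathsf k
\]
are bounded. After averaging over $\pm t$, the first factor is at least $(1-|\cos\xi_jt|)(|\varphi_j(\theta)|^2+|\varphi_j(\theta')|^2)$. Moreover $\iint(1-|\cos\xi t|)\,\mathsf k\,dt\,d\theta'\ge c|\xi|^{1+s}$ for $|\xi|\ge1$. So $\xi_j$ is bounded, and then $\varphi_j$ is bounded in $H^{(1+s)/2}$. Identify $\Gamma_j$ with $\Gamma$ by normal graphs. Along a subsequence, $\xi_j\to\xi$ and $\varphi_j\to\varphi$ in $L^2$. By Fatou's lemma and $\lambda(b_*)=0$,
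\[
\frac12\iiint|\varphi(\theta)-e^{i\xi t}\varphi(\theta')|^2\cosh(b_*t)\,\mathsf k\le\int\mathcal V_{b_*}|\varphi|^2\le\frac12\iiint\big(|\varphi(\theta)|-|\varphi(\theta')|\big)^2\cosh(b_*t)\,\mathsf k .
\]
The first integrand is pointwise at least the last one, so equality holds throughout. Thus $|\varphi|=\varphi_{b_*}>0$, and $\varphi(\theta)$ and $e^{i\xi t}\varphi(\theta')$ have the same argument almost everywhere. Therefore $\xi=0$ and, after multiplication by a constant, $\varphi=\varphi_{b_*}$.

\medskip\noindent\textbf{Step 2.} We reach a contradiction. If $\xi_j\ne0$ along a subsequence, divide \eqref{im} by $b_j\xi_j$ and let $j\to\infty$. The kernels converge, and they are dominated by $Ct^2e^{\beta|t|}\mathsf k$, whose integral in $(t,\theta')$ is bounded. So
\[
0=\iiint t\,\frac{\sinh(b_*t)}{b_*}\,\varphi_{b_*}(\theta)\varphi_{b_*}(\theta')\,\mathsf k ,
\]
where the fraction is read as $t$ if $b_*=0$. This is impossible, because the integrand is positive.

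Hence $\xi_j=0$ for large $j$. Then $\varphi_j$ is an eigenfunction of $T_{b_j}$ with eigenvalue $0$, while the largest eigenvalue of $T_{b_j}$ is positive. So $\varphi_j$ is orthogonal to the positive eigenfunction of $T_{b_j}$. Both functions converge to $\varphi_{b_*}$, a contradiction.
\end{proof}

We fix this $\alpha=\alpha(\Lambda)$ from now on.

\begin{proposition}[\textbf{Liouville theorem}]\label{liouville}
Let $\C\in\mathcal C_\Lambda$ and $\gamma=\gamma(\C)$. If $J\psi=0$ on $\partial\C\setminus\{0\}$ and
\[
\int_{\partial\C\cap\B_R}|\psi|\,d\sigma\le R^{n-1-\gamma+\alpha}\qquad\text{for all }R>0,
\]
then $\psi=0$.
\end{proposition}

\begin{proof}
Put $b=b_*+\alpha$ and $v(t,\theta)=e^{(\beta-b)t}\psi(e^t\theta)$. Since $\beta-b=\gamma-\alpha$, estimate \eqref{local} at every scale shows that $v$ is bounded on $\R\times\Gamma$, with uniformly bounded local $H^{(1+s)/2}$ norms. It solves weakly an equation $\mathcal Lv=0$ that is invariant under translations in $t$. By \eqref{sep}, $\mathcal L$ acts on $e^{i\xi t}\varphi$ through $T_{b+i\xi}$, and its transpose $\mathcal L^t$ acts through $T_{b-i\xi}$.

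Let $\varphi\in L^2(\Gamma)$, and let $w(t)=\int e^{i\xi t}\widehat w(\xi)\,d\xi$ with $\widehat w\in C_c^\infty(\R)$. By Lemma \ref{gap},
\[
\zeta(t,\cdot)=\int e^{i\xi t}\,\widehat w(\xi)\,T_{b-i\xi}^{-1}\varphi\,d\xi
\]
is a Schwartz function of $t$ with values in $H^{(1+s)/2}(\Gamma)$, and $\mathcal L^t\zeta=w\varphi$. By the bounds on $v$, we may use $\zeta$ as a test function. We obtain $\iint v\,w\,\varphi=0$ for all such $w$ and $\varphi$, so $v=0$.
\end{proof}

\begin{lemma}\label{nosuper}
Let $\C\in\mathcal C_\Lambda$ and $\gamma=\gamma(\C)$. There is no probability measure $\omega$ on $\partial\C\cap\overline{\B_1}$ such that
\[
\omega(\B_R)\le2R^{n-1-\gamma+\alpha}\ \text{ for }R<1,\qquad\int J\zeta\,d\omega\le0\ \text{ for all }0\le\zeta\in C_c^2\big((\partial\C\cap\B_{1/2})\setminus\{0\}\big).
\]
\end{lemma}

\begin{proof}
Suppose $\omega$ exists. Let $b=b_*+\alpha/2$ and $a=\beta+b<n-1$, and set
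\[
h=r^{-\gamma}\varphi_{b_*},\qquad h_1=r^{-a}\varphi_b .
\]
By \eqref{sep}, $Jh=0$ and $Jh_1>0$. The quotient $h_1/h$ tends to $\infty$ at the origin and to $0$ at infinity.

Choose a smooth, convex, nondecreasing function $\Phi$ that vanishes on $(-\infty,L]$ and is affine with slope one on $[2L,\infty)$. For large $L$, the function $\zeta=h\,\Phi(h_1/h)$ is supported in $\B_{1/4}$. By convexity, at each $x\neq0$ it is touched from below by a function $c_1h_1+c_2h$ with $c_1\ge0$, and the two differ on a set of positive measure. Hence $J\zeta>0$ on $\partial\C\setminus\{0\}$.

Let $\eta_\ep$ be a standard cutoff that vanishes in $\B_\ep$ and equals $1$ outside $\B_{2\ep}$. We have $J(\eta_\ep\zeta)\ge0$ in $\B_\ep$, and $J(\eta_\ep\zeta)\ge-C\ep^{-a-1-s}$ in $\B_{3\ep}\setminus\B_\ep$. Outside $\B_{3\ep}$ we have $|J((1-\eta_\ep)\zeta)|\le C\ep^{n-1-a}|x|^{-n-s}$. Therefore
\[
\int_{\{|x|>3\ep\}}J\zeta\,d\omega\le C\ep^{n-1-a}\int\frac{d\omega}{(\ep+|x|)^{n+s}}\le C\ep^{n-2-s-a-\gamma+\alpha}=C\ep^{\alpha/2}.
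\]
Since $\omega$ has no atom at the origin, letting $\ep\to0$ contradicts $J\zeta>0$.
\end{proof}

\section{Estimates near the singular points}

\subsection{Compact families of singular solutions}

\begin{definition}\label{class}
For $0<r_0\le\delta$ with $\delta$ small depending on $\Lambda$, let $\Z(\Lambda,\delta,r_0)$ be the set of triples $(g,E,S)$ with the following properties.
\begin{enumerate}[label=(Z\arabic*)]
\item $g\in\G_\Lambda$, and $S$ is a nonempty finite set whose points are at mutual distance at least $\Lambda^{-1}$.
\item $(E,S)$ is $\Lambda$-regular, and $\Hs_g[E]=0$ on $\Sigma$.
\item $Q(\varphi)\ge-\Lambda\|\varphi\|^2_{L^1(\Sigma)}$ for all $\varphi\in C^2_c(\Sigma)$.
\item For each $p\in S$, we have $|\nu\cdot\nabla d(p,\cdot)|\le\delta$ on $\Sigma\cap B_{r_0}(p)$. Also $|(E_{p,r}\triangle P)\cap\B_1|\ge\Lambda^{-1}$ for all $r\le r_0$ and all flat $P$.
\end{enumerate}
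\end{definition}

We give $\Z(\Lambda,\delta,r_0)$ the $C^\infty$ topology in $g$, the $L^1$ topology in $E$ and the Hausdorff topology in $S$. It is a separable metrizable space. All four conditions pass to the limit under convergence of $\Lambda$-regular pairs. So, by the Arzel\`a--Ascoli theorem, the projection $\pi(g,E,S)=g$ is proper, and convergence in $\Z$ implies convergence of the pairs.

\begin{lemma}\label{exhaust}
Let $\partial E$ be an $s$-minimal surface of finite Morse index in $(M,g)$. Assume that its singular set $S$ is nonempty and consists of conical points. Then there is an integer $\Lambda$ such that, for every small $\delta>0$, we have $(g,E,S)\in\Z(\Lambda,\delta,1/k)$ for all large integers $k$.
\end{lemma}

\begin{proof}
Conical points are isolated in $S$, so $S$ is finite. The convergence of the blow-ups gives (Z2) and the lower bound in (Z4) for some $\Lambda$ and all small $r$. It also gives $\nu\cdot\nabla d(p,\cdot)\to0$ at each $p\in S$.

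For (Z3), let $\varphi_1,\dots,\varphi_m$ span a maximal subspace of $C_c^\infty(\Sigma)$ on which $Q$ is negative definite, with $Q(\varphi_i,\varphi_l)=-\delta_{il}$. For any $\varphi\in C_c^\infty(\Sigma)$, the function $\varphi+\sum_iQ(\varphi,\varphi_i)\varphi_i$ is $Q$-orthogonal to this subspace. By maximality, $Q(\varphi)\ge-\sum_iQ(\varphi,\varphi_i)^2$. Finally, $|Q(\varphi,\varphi_i)|\le\|J\varphi_i\|_{L^\infty}\|\varphi\|_{L^1}$.
\end{proof}

Regard $\mathcal C_\Lambda$ as a compact subset of $L^1(\B_1)$. By Tietze's theorem, and by averaging over $O(n)$, we extend $\gamma$ to a continuous $O(n)$-invariant function $\gamma:L^1(\B_1)\to[\gamma_0,\beta]$. For $(g,E,S)\in\Z(\Lambda,\delta,r_0)$ and $p\in S$, define the \emph{weight}
\[
W_p(r)=\exp\int_r^{r_0}\big(\gamma(E_{p,t})-\alpha\big)\frac{dt}t,\qquad0<r\le r_0 .
\]
For fixed $r$ it depends continuously on the triple. It satisfies $W_p(r_0)=1$ and
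\begin{equation}\label{Wbounds}
(r'/r)^\alpha\le\frac{W_p(r)}{W_p(r')}\le(r'/r)^{\beta-\alpha}\qquad\text{for }r\le r'\le r_0 .
\end{equation}

\begin{lemma}\label{blowup}
Let $(g_j,E_j,S_j)\in\Z(\Lambda,\delta_j,r_j)$ with $\delta_j\to0$. Let $p_j\in S_j$ and $t_j/r_j\to0$. Along a subsequence, $(E_j)_{p_j,t_j}$ converges to a cone $\C\in\mathcal C_\Lambda$, and
\[
\frac{W_{p_j}(Rt_j)}{W_{p_j}(t_j)}\to R^{\alpha-\gamma(\C)}\qquad\text{for every }R>0 .
\]
\end{lemma}

\begin{proof}
By (Z2) there is a $\Lambda$-regular limit with zero nonlocal mean curvature. By (Z4) it satisfies $x\cdot\nu=0$, so it is a cone, and it is at distance at least $\Lambda^{-1}$ from the flat sets. Rescaling turns the constant in (Z3) into $\Lambda t_j^{n+s}$, so $Q\ge0$ in the limit. For each fixed $R$ we have $(E_j)_{p_j,Rt_j}\to\C$ in $L^1(\B_1)$. The last claim follows by dominated convergence.
\end{proof}

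If $\mathcal C_\Lambda$ is empty, the same argument shows that $\Z(\Lambda,\delta,r_0)$ is empty for small $\delta$. We disregard this case.

\subsection{The weighted estimate}

For a signed measure $\mu$ on $M$, put
\[
\|\mu\|_*=\max_{p\in S}\ \sup_{0<r\le r_0}\frac{|\mu|(B_r(p))}{r^{n-1}W_p(r)} .
\]
We call a function $\psi$ on $\Sigma$ \emph{tame} if $\|\psi\,d\sigma\|_*<\infty$. A variation of type (a) always has finite norm, since $|\mu|(B_r)\le Cr^n/\ep$ and $W_p\ge1$.

\begin{proposition}[\textbf{Weighted estimate}]\label{weighted}
If $\delta$ is small enough depending on $\Lambda$, then for every $r_0\le\delta$ there is $C=C(\Lambda,\delta,r_0)$ with the following property. Let $(g,E,S)\in\Z(\Lambda,\delta,r_0)$, and let $\mu$ be a variation of $E$ with datum $F$. For type (a), assume that $(g',E',S')\in\Z(\Lambda,\delta,r_0)$ for some $g'$ and $S'$. For type (b), assume that $\psi$ is tame. Then
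\[
\|\mu\|_*\le C\big(|\mu|(M)+\|F\|_{L^\infty}\big).
\]
\end{proposition}

\begin{proof}
Suppose not. Then there are $r_j\le\delta_j\to0$, triples in $\Z(\Lambda,\delta_j,r_j)$, and variations $\mu_j$ which, after multiplication by positive constants, satisfy
\[
\|\mu_j\|_*=1,\qquad|\mu_j|(M)+\|F_j\|_{L^\infty}\le(r_j/j)^{n+s}.
\]

\noindent\textbf{Step 1.} We rescale. Choose $p_j\in S_j$ and $t_j\le r_j$ with $|\mu_j|(B_{t_j}(p_j))\ge\frac12t_j^{n-1}W_j(t_j)$, where $W_j=W_{p_j}$. Since $W_j\ge1$, we have $t_j/r_j\to0$. By Lemma \ref{blowup}, we may assume that $E_j$, viewed in the metric $t_j^{-2}g_j$ around $p_j$, converges to some $\C\in\mathcal C_\Lambda$.

In that metric, $\widetilde\mu_j=\mu_j/(t_j^{n-1}W_j(t_j))$ is a variation with datum $t_j^{1+s}F_j/W_j(t_j)$, which tends to zero uniformly. It satisfies
\begin{equation}\label{resc}
|\widetilde\mu_j|(\B_1)\ge\frac12,\qquad|\widetilde\mu_j|(\B_R)\le R^{n-1}\frac{W_j(Rt_j)}{W_j(t_j)}\quad\text{for }R\le r_j/t_j .
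\end{equation}
The complement of $\B_{r_j/t_j}$ contributes at most $t_j^{1+s}r_j^{-n-s}|\mu_j|(M)\to0$ to the mass of $(1+d(p_j,\cdot))^{-n-s}|\widetilde\mu_j|$. Together with \eqref{Wbounds}, this gives the mass conditions of Lemma \ref{compact}.

\medskip\noindent\textbf{Step 2.} For type (a), we show that the rescaled $E_j'$ also converge to $\C$. Write $\widetilde\mu_j=\widetilde\ep_j^{\,-1}(\chi_{E_j'}-\chi_{E_j})\,d\widetilde V$. The first inequality in \eqref{resc} shows that $\widetilde\ep_j$ is bounded.

Pass to a subsequence. If $\dist(p_j,S_j')/t_j\to\infty$, then by (Z2) the rescaled $E_j'$ converge to a translate of a flat set. Otherwise, by Lemma \ref{blowup} applied to $(g_j',E_j',S_j')$, they converge to a translate of a linear image of an element of $\mathcal C_\Lambda$. In both cases the limit has the form $\C'+e$, where $\C'$ is a cone and $e\in\R^n$. In the second case we take $e$ to be the limit of the rescaled singular point. By \eqref{resc} and \eqref{Wbounds},
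\begin{equation}\label{decay}
\big|\big(\C\triangle(\C'+e)\big)\cap\B_R\big|\le CR^{n-1-\alpha}\qquad\text{for }R\ge1 .
\end{equation}
Dividing by $R^n$ and letting $R\to\infty$ gives $\C'=\C$, so we are in the second case. Dividing by $R^{n-1}$ gives
\[
\int_{\partial\C\cap\B_1}|e\cdot\nu|\,d\sigma\le\liminf_{R\to\infty}R\,\big|\big(\C\triangle(\C+e/R)\big)\cap\B_1\big|=0 .
\]
So $\C$ is invariant under translations along $e$. If $e\ne0$, then $\C$ is smooth at the origin, hence flat, which is false. Thus $e=0$, as claimed.

\medskip\noindent\textbf{Step 3.} Lemma \ref{compact} now gives a solution of $J\psi=0$ on $\partial\C\setminus\{0\}$. By \eqref{resc} and Lemma \ref{blowup},
\[
\int_{\partial\C\cap\B_1}|\psi|\ge\frac12,\qquad\int_{\partial\C\cap\B_R}|\psi|\le R^{n-1-\gamma(\C)+\alpha}\quad\text{for all }R>0 .
\]
This contradicts Proposition \ref{liouville}.
\end{proof}

\begin{proposition}\label{positive}
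If $\delta$ is small enough depending on $\Lambda$, the following holds for all $r_0\le\delta$ and all $(g,E,S)\in\Z(\Lambda,\delta,r_0)$. If $\psi\ge0$ solves $J\psi=F$, where $F$ is bounded and $F=-1$ near $S$, then $\psi$ is not tame.
\end{proposition}

\begin{proof}
Suppose there are tame counterexamples $\psi_j$ for triples in $\Z(\Lambda,\delta_j,r_j)$ with $\delta_j\to0$. Fix $p_j\in S_j$ and put
\[
m_j(r)=\frac1{r^{n-1}W_{p_j}(r)}\int_{B_r(p_j)}\psi_j\,d\sigma .
\]
This function is bounded. It is positive, because $J\psi_j\ge0$ on any open set where $\psi_j$ vanishes. Choose $\bar t_j\le r_j/j$ such that $F_j=-1$ in $B_{\bar t_j}(p_j)$. Then choose $t_j\le\bar t_j$ with $m_j(t_j)\ge\frac12\sup_{(0,\bar t_j]}m_j$.

Rescale by $t_j$, and let $\omega_j$ be the restriction of $\psi_j\,d\sigma$ to $\B_1$, normalized to have mass one. By Lemma \ref{blowup}, along a subsequence the sets converge to some $\C\in\mathcal C_\Lambda$ and $\omega_j\rightharpoonup\omega$. Here $\omega$ is a probability measure on $\partial\C\cap\overline{\B_1}$ with $\omega(\B_R)\le2R^{n-1-\gamma(\C)+\alpha}$ for $R<1$.

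Let $0\le\zeta\in C_c^2(\B_{1/2}\setminus\{0\})$, and let $J_j$ be the rescaled Jacobi operator. Then $\int\psi_jJ_j\zeta\le0$, and $J_j\zeta\ge0$ outside $\B_1$. So $\int J_j\zeta\,d\omega_j\le0$. Since $J_j\zeta\to J\zeta$ uniformly in $\B_1$, we get $\int J\zeta\,d\omega\le0$. This contradicts Lemma \ref{nosuper}.
\end{proof}

From now on we fix $\delta=\delta_\Lambda$ so that Propositions \ref{weighted} and \ref{positive} hold, and we write $\Z=\Z(\Lambda,\delta_\Lambda,r_0)$.

\subsection{The index of the Jacobi operator on tame functions}

Fix $(g,E,S)\in\Z$. In this subsection, constants may depend on this triple. Let $\T$ be the space of tame solutions of $J\psi=F$, with $F$ ranging over $L^\infty(\Sigma)$. Let $\T_0=\{\psi\in\T:J\psi=0\}$.

\begin{proposition}[\textbf{Negative index}]\label{index}
The dimension $m$ of $\T_0$ is finite, and there are linearly independent functions $G_0,\dots,G_m\in L^1(\Sigma)$ such that
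\[
\int_\Sigma G_i\,J\psi\,d\sigma=0\qquad\text{for all }\psi\in\T\text{ and }i=0,\dots,m .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We find $r,L>0$ such that, with $\chi=\chi_{\{\rho\ge r\}}$,
\begin{equation}\label{coercive}
\Q(\varphi):=Q(\varphi)+L\int_\Sigma\chi\varphi^2\ge\|\varphi\|_{L^1}^2\qquad\text{for all }\varphi\in C_c^2(\Sigma).
\end{equation}
By (Z4), the distance to $p\in S$ has no critical points on $\Sigma\cap B_{r_0}(p)$. So $\Sigma$ meets every small sphere around $p$. For small $r$, bounded geometry then provides $\zeta\in C_c^2(\Sigma\cap\{2r<\rho<3r\})$ with
\[
0\le\zeta\le1,\qquad Q(\zeta)\le Cr^{n-2-s},\qquad J\zeta\ge cr^{-1-s}\ \text{ on }\{\rho<r\}.
\]
Let $a_1=\int_{\{\rho<r\}}|\varphi|$ and $a_2=\int_{\{\rho\ge r\}}|\varphi|$. Apply (Z3), extended by density, to $|\varphi|+\tau a_1r^{1-n}\zeta$, where $\tau\in(0,1)$. Since $Q(|\varphi|)\le Q(\varphi)$, we get
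\[
-C(a_1+a_2)^2\le Q(\varphi)-(2c\tau-C\tau^2)\,r^{-n-s}a_1^2+C_r\,a_1a_2 .
\]
Take first $\tau$ and then $r$ small. This gives $Q(\varphi)\ge2a_1^2-C_r'a_2^2$. Since $a_2^2\le\sigma(\Sigma)\int\chi\varphi^2$, inequality \eqref{coercive} holds for large $L$.

\medskip\noindent\textbf{Step 2.} We construct a space on which $J$ has index zero. Let $X_\ep$ be the space of $H^{(1+s)/2}$ functions on $\Sigma$ that vanish on $\{\rho\le\ep\}$. On $X_\ep$ the potential $\mathcal V$ is bounded, so \eqref{coercive} and compactness show that $\Q$ is coercive there. Let $X$ be the completion of $\bigcup_\ep X_\ep$ with respect to $\Q^{1/2}$. By \eqref{coercive}, the inclusion extends to a continuous map $X\to L^1(\Sigma)$.

For $F\in L^\infty$, the functional $\varphi\mapsto\int F\varphi$ has a Riesz representative in $X$. Let $BF$ be its image in $L^1$. It is the $L^1$ limit of the minimizers $\psi_\ep$ of $\frac12\Q(\varphi)-\int F\varphi$ in $X_\ep$. These are nonnegative if $F\ge0$. Estimate \eqref{local} is unaffected by the bounded potential $L\chi$, and it applies to $\psi_\ep$ in $\{\rho>\ep\}$. Passing to the limit, we find that
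\[
(-J+L\chi)BF=F,\qquad B1\ge0,
\]
and that $BF$ is bounded in $C^\vartheta(\{\rho\ge r\})$ by $C\|F\|_{L^\infty}$. So $B$ is injective, and $\chi B$ is a compact operator on $L^\infty$. Put $\mathcal D=B(L^\infty)$. Since $JB=L\chi B-\mathrm{Id}$, the map $J:\mathcal D\to L^\infty$ has finite-dimensional kernel and cokernel, of equal dimension.

\medskip\noindent\textbf{Step 3.} We show that $\T$ is a proper subspace of $\mathcal D$. Let $\psi\in\T$. By \eqref{local} and \eqref{Wbounds}, $|\psi|\le C\rho^{\alpha-\beta}$. In particular $F=(-J+L\chi)\psi$ is bounded. For a Lipschitz function $\eta$ that vanishes near $S$, testing with $\eta^2\psi$ gives
\begin{equation}\label{ims}
\Q(\eta\psi)=\int F\eta^2\psi+\frac12\iint(\eta(x)-\eta(y))^2\psi(x)\psi(y)K_g(x,y).
\end{equation}
Let $\eta_\ep$ vanish on $\{\rho\le\ep\}$, equal $1$ on $\{\rho\ge2\ep\}$, and have gradient at most $C/\ep$. We estimate separately the pairs at distance less than $\ep/2$ and the remaining pairs, and obtain
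\[
\iint(\eta_\ep(x)-\eta_\ep(y))^2|\psi(x)||\psi(y)|K_g(x,y)\le C\ep^{n-2-s}\,\ep^{2(\alpha-\beta)}=C\ep^{2\alpha}.
\]
So \eqref{ims} with $\eta=\eta_\ep-\eta_{\ep'}$ shows that $\eta_\ep\psi$ is Cauchy in $X$. For $\varphi\in C^2_c(\Sigma)$ we have
\[
\Q(\eta_\ep\psi,\varphi)=\int\eta_\ep\psi\,(-J+L\chi)\varphi\longrightarrow\int F\varphi .
\]
Hence the limit is the Riesz representative of $F$, and $\psi=BF$. This proves $\T\subset\mathcal D$.

On the other hand, $B1\ge0$ satisfies $J(B1)=L\chi B1-1$. By Proposition \ref{positive}, $B1\notin\T$. Restricting an operator of index zero to a proper subspace makes the index negative. So $m<\infty$, and $J(\T)$ has codimension at least $m+1$ in $L^\infty$.

\medskip\noindent\textbf{Step 4.} We show that $J(\T)$ is weak-$*$ closed. By the Krein--\v Smulian theorem and the separability of $L^1$, it suffices to consider a bounded sequence $F_j=J\psi_j$ converging weak-$*$ to some $F$. Subtracting elements of $\T_0$, we may assume that $\|\psi_j\|_{L^1}=\dist_{L^1}(\psi_j,\T_0)$.

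If these norms are bounded, Proposition \ref{weighted} bounds $\|\psi_j\,d\sigma\|_*$. By \eqref{local} and Lemma \ref{compact}, a subsequence then converges in $L^1$ to a tame solution of $J\psi=F$. If they are unbounded, the same argument applied to $\psi_j/\|\psi_j\|_{L^1}$ produces an element of $\T_0$ at distance one from $\T_0$, which is absurd.

Thus $J(\T)$ is the common kernel of the elements of $L^1$ that annihilate it. By Step 3, these elements span a space of dimension at least $m+1$.
\end{proof}

\section{Generic regularity}

\subsection{Perturbing the metric away from the surface}

For a metric $g$ and a small symmetric $2$-tensor $\tau$, let
\[
g^\tau=\Big(\frac{\det g}{\det(g+\tau)}\Big)^{1/n}(g+\tau).
\]
This metric has the same volume form as $g$. Its derivative at $\tau=0$ is the trace-free part $\tau^\circ$ of $\tau$.

Fix $(g_0,E_0,S_0)\in\Z$, with regular part $\Sigma_0$. Let $P_t$ and $H$ be the heat semigroup and the heat kernel of $g_0$. For $\tau$ with compact support in $M\setminus\partial E_0$ and $x\in\partial E_0$, define
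\[
f_\tau(x)=-\frac{c_{n,s}}2\int_0^\infty\!\!\int_0^\infty\!\!\int_M\tau^\circ\big(\nabla P_{t_1}u_{E_0},\nabla H(x,\cdot,t_2)\big)\,dV\,\frac{dt_1\,dt_2}{(t_1+t_2)^{1+s/2}} .
\]
Near the support of $\tau$ the function $u_{E_0}$ is locally constant, and $x$ is at positive distance from this support. By \eqref{heat}, the two gradients are $O(e^{-ct_i-c/t_i})$ there. So $f_\tau$ is bounded, and it is linear in $\tau$.

\begin{lemma}\label{forcing}
Let $\mathcal P$ be a finite-dimensional space of tensors with compact support in $M\setminus\partial E_0$. Let $g_j\to g_0$ in $\G$ and $\tau_j,\tau_j'\to0$ in $\mathcal P$. Assume that $(g_j^{\tau_j'},E_j',S_j')\to(g_0,E_0,S_0)$ in $\Z$. Then, uniformly on $\partial E_j'\setminus S_j'$,
\[
\Hs_{g_j^{\tau_j}}[E_j']=f_{\tau_j'-\tau_j}+o(|\tau_j'-\tau_j|),
\]
where $f_\tau$ is given by the same formula near $\partial E_0$.
\end{lemma}

\begin{proof}
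Write $g'=g_j^{\tau_j}$, $g''=g_j^{\tau_j'}$ and $u=u_{E_j'}$. Let $O$ be a compact subset of $M\setminus\partial E_0$ that contains all the supports. For large $j$, the boundary $\partial E_j'$ stays at a fixed distance from $O$.

Let $x\in\partial E_j'\setminus S_j'$. The two metrics agree near $x$. By the off-diagonal and localization estimates \cite[Lemmas 2.16 and 2.18]{CFS1}, their heat kernels with pole $x$ differ by $O(e^{-c/t})$. Hence
\[
\Hs_{g''}[E_j'](x)-\Hs_{g'}[E_j'](x)=\frac{c_{n,s}}2\int_0^\infty\big(P''_tu-P'_tu\big)(x)\,\frac{dt}{t^{1+s/2}},
\]
and the integral converges absolutely. The volume forms agree, so Duhamel's formula reads
\[
\big(P''_tu-P'_tu\big)(x)=-\int_0^t\int_O\big((g'')^{-1}-(g')^{-1}\big)\big(dP''_{t-t_2}u,\,dH_{g'}(x,\cdot,t_2)\big)\,dV\,dt_2 .
\]
Now $\Hs_{g''}[E_j']=0$. Also, with indices raised by $g_0$,
\[
(g'')^{-1}-(g')^{-1}=-(\tau_j'-\tau_j)^\circ+o(|\tau_j'-\tau_j|).
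\]
The heat kernels converge to that of $g_0$, and $u\to u_{E_0}$ in $L^1$. The lemma follows by dominated convergence, using the bounds $O(e^{-ct_i-c/t_i})$ on $O$.
\end{proof}

\begin{lemma}[\textbf{Transversality}]\label{transv}
Let $G\in L^1(\Sigma_0)$. If $\int_{\Sigma_0}Gf_\tau\,d\sigma=0$ for every $\tau$ with compact support in $M\setminus\partial E_0$, then $G=0$.
\end{lemma}

\begin{proof}
By Fubini's theorem, the hypothesis says that the symmetric tensor
\[
\mathsf S(w)=\int_0^\infty\!\!\int_0^\infty\nabla P_{t_1}u_{E_0}(w)\odot\nabla P_{t_2}(G\,d\sigma)(w)\,\frac{dt_1\,dt_2}{(t_1+t_2)^{1+s/2}}
\]
is a multiple of the metric at every $w\notin\partial E_0$. Let $x_0\in\Sigma_0$ be a Lebesgue point of $G$. Put $w_\ep=\exp_{x_0}(\ep\nu(x_0))$, and rescale by $\ep$ in normal coordinates with $\nu(x_0)=e_n$.

The rescaled $u_{E_0}$ converges to $-\operatorname{sign}(x_n)$. The rescaled measure $G\,d\sigma$ converges to $G(x_0)$ times surface measure on $\{x_n=0\}$. The rescaled heat kernels converge to the Euclidean one, together with their gradients. Moreover $\int_{B_r(x_0)}|G|\,d\sigma\le Cr^{n-1}$ for all $r$. So, by \eqref{heat}, the two rescaled gradients at $w_\ep$ are bounded by $Ct_1^{-1/2}e^{-c/t_1}$ and $Ct_2^{-1}e^{-c/t_2}$. The product of these bounds is integrable against $(t_1+t_2)^{-1-s/2}$.

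Let $\mathsf g_t=(4\pi t)^{-1/2}e^{-1/(4t)}$. The two rescaled gradients converge to $-2\mathsf g_{t_1}e_n$ and to $-G(x_0)\,\mathsf g_{t_2}e_n/(2t_2)$. By dominated convergence,
\[
\ep^{1+s}\,\mathsf S(w_\ep)\longrightarrow G(x_0)\bigg(\int_0^\infty\!\!\int_0^\infty\frac{\mathsf g_{t_1}\mathsf g_{t_2}}{t_2\,(t_1+t_2)^{1+s/2}}\,dt_1\,dt_2\bigg)\,e_n\otimes e_n .
\]
The limit is a multiple of the identity and the integral is positive. Hence $G(x_0)=0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proposition}\label{nowhere}
Every point of $\Z$ has a closed neighborhood $\mathcal N$ such that $\pi(\mathcal N)$ is nowhere dense in $\G$.
\end{proposition}

\begin{proof}
Fix $(g_0,E_0,S_0)\in\Z$, and let $m$ and $G_0,\dots,G_m$ be as in Proposition \ref{index}. By Lemma \ref{transv}, the map
\[
\tau\longmapsto\Big(\int_{\Sigma_0}G_if_\tau\,d\sigma\Big)_{i=0}^m
\]
is onto $\R^{m+1}$. Choose an $(m+1)$-dimensional space $\mathcal P$ of tensors, with compact support in $M\setminus\partial E_0$, on which this map is an isomorphism. Then
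\begin{equation}\label{notrange}
f_\tau\notin J(\T)\qquad\text{for every }\tau\in\mathcal P\setminus\{0\}.
\end{equation}
Choose also $\zeta_1,\dots,\zeta_m\in C(M)$ such that $\psi\mapsto(\int\zeta_i\psi\,d\sigma)_i$ is injective on $\T_0$. Put
\[
\Xi_g(E)=\Big(\int_E\zeta_i\,dV_g\Big)_{i=1}^m\in\R^m .
\]

\noindent\textbf{Step 1.} We claim that there are $C>0$ and neighborhoods $\mathcal U$ of $g_0$ in $\G$, $\mathcal O$ of $0$ in $\mathcal P$, and $\mathcal N'$ of $(g_0,E_0,S_0)$ in $\Z$ with the following property. If $g\in\mathcal U$, $\tau,\tau'\in\mathcal O$, and both $(g^\tau,E,S)$ and $(g^{\tau'},E',S')$ belong to $\mathcal N'$, then
\begin{equation}\label{lipschitz}
|\tau'-\tau|\le C\,|\Xi_g(E')-\Xi_g(E)| .
\end{equation}
Suppose not. Then there are $g_j\to g_0$, $\tau_j,\tau_j'\to0$, and triples $(g_j^{\tau_j},E_j,S_j)$ and $(g_j^{\tau_j'},E_j',S_j')$ converging to $(g_0,E_0,S_0)$, such that
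\begin{equation}\label{contra}
|\tau_j'-\tau_j|>j\,|\Xi_{g_j}(E_j')-\Xi_{g_j}(E_j)| .
\end{equation}
Put
\[
\ep_j=|\tau_j'-\tau_j|+\operatorname{Vol}_{g_j}(E_j\triangle E_j'),\qquad\mu_j=\ep_j^{-1}(\chi_{E_j'}-\chi_{E_j})\,dV_{g_j}.
\]
Along a subsequence, $(\tau_j'-\tau_j)/\ep_j\to\tau\in\mathcal P$. By Lemma \ref{forcing}, $\mu_j$ is a variation of $E_j$ of type (a) for the metric $g_j^{\tau_j}$, and its data converge uniformly to $f_\tau$.

Proposition \ref{weighted} gives $\|\mu_j\|_*\le C$. By \eqref{Wbounds}, the measures $|\mu_j|$ therefore have uniformly small mass near $S_0$. Lemma \ref{compact} yields a function $\psi$ on $\Sigma_0$ with
\[
J\psi=f_\tau,\qquad|\tau|+\|\psi\|_{L^1}=1 .
\]
The weights converge, so $\psi$ is tame. By \eqref{notrange}, $\tau=0$ and hence $\psi\in\T_0$. Dividing \eqref{contra} by $\ep_j$ gives $\int\zeta_i\psi\,d\sigma=0$ for all $i$. So $\psi=0$, a contradiction.

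\medskip\noindent\textbf{Step 2.} Let $\mathcal N\subset\mathcal N'\cap\pi^{-1}(\mathcal U)$ be a closed neighborhood of $(g_0,E_0,S_0)$. Since $\pi$ is proper, $\pi(\mathcal N)$ is closed in $\G$. Let $g\in\pi(\mathcal N)$. By \eqref{lipschitz}, the set
\[
\{\tau\in\mathcal O:\ g^\tau\in\pi(\mathcal N)\}
\]
is the image of a subset of $\R^m$ under a Lipschitz map. It therefore has Lebesgue measure zero in $\mathcal P\cong\R^{m+1}$. So there are arbitrarily small $\tau$ with $g^\tau\notin\pi(\mathcal N)$, and $\pi(\mathcal N)$ has empty interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda$ and $k\ge1/\delta_\Lambda$ be integers. The space $\Z(\Lambda,\delta_\Lambda,1/k)$ is separable and metrizable, so countably many of the neighborhoods in Proposition \ref{nowhere} cover it. Hence
\[
\bigcup_{\Lambda,k}\pi\big(\Z(\Lambda,\delta_\Lambda,1/k)\big)
\]
is contained in a countable union of closed nowhere dense subsets of $\G$. By Lemma \ref{exhaust}, this set contains every metric that carries an $s$-minimal surface of finite index with a nonempty singular set consisting of conical points.
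\end{proof}

\begin{proof}[Proof of Theorem \ref{yau}]
Let $n\le n_s^*$ and $\partial E\in\mathcal A_m(M,g)$. By \cite{CFS2}, $\partial E$ is an $s$-minimal surface of index at most $m$. We use two further facts from the regularity theory in \cite[Section 4]{CFS2}, which is based on the monotonicity formula of \cite{CFS1}.
\begin{itemize}
\item \emph{Blow-up and dimension reduction.} At any $p\in\partial E$, every sequence $E_{p,r_j}$ with $r_j\to0$ has a subsequence that converges in $L^1_{\rm loc}$, with boundaries converging locally in Hausdorff distance, to an $s$-minimal cone. For $n\le n_s^*$ this cone is smooth away from the origin.
\item \emph{Improvement of flatness.} If, in a small ball, $\partial E$ is sufficiently close to a hyperplane through the center and separates its two sides, then in a smaller ball $\partial E$ is a smooth graph with scale-invariant estimates.
\end{itemize}
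The second fact shows that the convergence in the first one is smooth away from the origin. It also shows that the limit is not a half-space when $p$ is singular. So all singular points of $\partial E$ are conical, and Theorem \ref{main} shows that there are none for generic $g$.

The existence of the surfaces $\partial E^{\mathfrak p}\in\mathcal A_{\mathfrak p}(M,g)$ with the stated perimeter bounds is the main theorem of \cite{CFS2}. Finally, $n_s^*\ge4$ for all $s$ by \cite[Theorem 1.1]{Tho}, and $n_s^*=8$ for $s$ close to $1$ by \cite[Theorem 1.1]{DSTV}.
\end{proof}

\end{document}
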